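\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{contents}[theorem]{Contents}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The section conjecture over totally real fields]{The section conjecture for the thrice punctured line over totally real fields and for split affine hyperelliptic curves}
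\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H30, 14G05, 11F80, 14P25}

\begin{abstract}
We prove Grothendieck's section conjecture for the projective line minus three points over every totally real number field. As an application we prove the conjecture for every affine hyperelliptic curve $y^2=f(x)$ over $\Q$ such that $f$ has five rational roots, whatever the rank of its Jacobian, and for infinitely many once punctured elliptic curves of positive rank. The proof combines the real and the $p$-adic section conjectures with potential modularity for a tower of hypergeometric families of abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

\begin{notation}
For a field $k$ of characteristic zero let $G_k=\Gal(\overline k|k)$. By a curve we mean a smooth, geometrically connected curve. The smooth compactification of a curve $X$ is denoted by $X^c$, and the points of $X^c-X$ are called cusps. A section of a curve $X$ over $k$ is a continuous splitting of the exact sequence
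\[
1\longrightarrow\pi_1(X_{\overline k})\longrightarrow\pi_1(X)\longrightarrow G_k\longrightarrow1.\tag{1.1.1}
\]
A point of $X(k)$ gives rise to a $\pi_1(X_{\overline k})$-conjugacy class of sections. Throughout, $U$ denotes $\PP^1-\{0,1,\infty\}$ with coordinate $t$.
\end{notation}

\begin{definition}
A section is \emph{cuspidal} if its image lies in a decomposition group at a cusp. It is \emph{geometric} if it is cuspidal or comes from a point of $X(k)$. Let $X$ be a hyperbolic curve over a number field. We say that \emph{the section conjecture holds for $X$} if all sections of $X$ are geometric. (The point or cusp is then unique, by Lemma 2.2.)
\end{definition}

Grothendieck conjectured that this is always the case. We prove the following two results.

\begin{theorem}
Let $X$ be a curve over a totally real number field. Assume that $X$ has a non-constant morphism to $U$ defined over a totally real finite extension. Then the section conjecture holds for $X$. In particular it holds for $U$ over every totally real number field.
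\end{theorem}

\begin{theorem}
Let $f\in\Q[x]$ be a separable polynomial with at least five rational roots. Then the section conjecture holds for the affine curve $y^2=f(x)$ over $\Q$.
\end{theorem}

Nothing is assumed about Mordell--Weil or Tate--Shafarevich groups, or about the integrality of the sections. Theorem 1.4 applies, for instance, to every curve of genus two over $\Q$ with rational Weierstrass points, once a single Weierstrass point is removed. Such a curve has no non-constant units. Although Theorem 1.4 is a statement over $\Q$, its proof needs Theorem 1.3 over real biquadratic fields. We also treat polynomials of degree $2g+1$ whose roots are merely real. The conjecture holds for a proportion at least $1-g2^{1-g}$ of the resulting affine curves (Corollary 5.6), and for an explicit family of once punctured elliptic curves of positive rank (Example 5.7).

The local forms of the conjecture are known. The real one is due to Mochizuki \cite{Mo}, and P\'al \cite{Pa} derived it from Smith's fixed point theorem. The $p$-adic one, for projective curves, is the main result of the recent preprint \cite{OA}. Over number fields these results and the work of Stoll \cite{Sto} settle projective hyperbolic curves with a non-constant map to an abelian variety whose Mordell--Weil and Tate--Shafarevich groups are finite. Zhou \cite{Zh}, building on Steklov \cite{Ste}, reduced the Fermat curves over $\Q$ to this situation by means of modularity. Hoshi \cite{Ho} and Stix \cite{Sti} treated birational sections subject to integrality conditions, the latter over totally real and imaginary quadratic fields. For general projective curves Betts and Stix \cite{BS} proved, over fields with no CM subfield, that locally geometric sections give only finitely many points at each finite place.

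A section $s$ of $U$ gives a point $x_w$ at every finite place $w$, and we have to show that these points are algebraic. Pulling back the cohomology of a family of abelian varieties along $s$ gives a compatible system of Galois representations. This idea appears in \cite{HV}, \cite{Sti}, \cite{PVZ} and \cite{BaG}. It meets three obstacles. The system may be infinitely ramified, since $x_w$ could reduce to a cusp for infinitely many $w$. Over fields of even degree a Hilbert modular form is not always known to come from an abelian variety. Finally, even when it does, the Galois representation does not usually determine $x_w$.

We avoid the first obstacle by using hypergeometric families with finite local monodromy, as Alp\"oge \cite{Al} did in his work on the effective Mordell conjecture. There is one family for every odd prime power $N=p^k$. Its exponents are taken from a series of Hodge classes on Fermat surfaces studied by Aoki and Shioda \cite{AS}. Modulo two the resulting representation is dihedral, as it is for Darmon's Frey curves \cite{Da}, and it is governed by the Kummer class of $4t(1-t)$. When this class is non-trivial at a place $w$ above $p$, the representation is supercuspidal at $w$. This removes the other two obstacles together. The factor $4$ guarantees that, up to a symmetry of $U$, this happens at almost \emph{every} place $w$, for all large $k$. The same congruence modulo two then identifies the global Kummer classes of $s$ with those of $x_w$.

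The method needs a cusp and a totally real field. It does not prove the conjecture for projective curves (but see Corollary 5.4) or over fields with complex places. The preprint \cite{OA} is used only in Lemma 2.2$(ii)$. Without it our results hold for all sections which are geometric at every finite place.

\begin{contents}
In Section 2 we define the local points of a section and reduce Theorem 1.3 to the case of $U$ (Theorem 2.6). In Section 3 we construct the families and the compatible systems attached to a section. In Section 4 we show that the local points are algebraic and prove Theorem 2.6. Section 5 contains the applications to hyperelliptic curves.
\end{contents}

\section{Basic setup}

\begin{definition}
Let $s$ be a section of a curve $X$ over $k$. A \emph{neighbourhood} of $s$ is the finite \'etale cover $Y\to X$ given by an open subgroup of $\pi_1(X)$ containing $s(G_k)$. It is a curve over $k$. We may regard $s$ as a section $s_Y$ of $Y$, and we let $s_Y^c$ denote the induced section of $Y^c$. The covers $Y_{\overline k}$ are cofinal among the connected finite \'etale covers of $X_{\overline k}$, as one sees by multiplying $s(G_k)$ with characteristic open subgroups of $\pi_1(X_{\overline k})$. If $X$ is hyperbolic, those with $Y^c$ of genus at least two are already cofinal.

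The group $\pi_1(X)$ acts on the set $\widetilde X=\varprojlim Y^c(\overline k)$. We say that $s$ is \emph{supported at} $x\in X^c(k)$ if $s(G_k)$ fixes a point of $\widetilde X$ above $x$. The fixed points of $s(G_k)$ form the set $\varprojlim Y^c(k)$. If $x\in X(k)$, then $s$ is supported at $x$ exactly when it comes from $x$. So $s$ is geometric if and only if it is supported at some point. Supports are preserved by extensions of $k$ and by non-constant morphisms of curves. Moreover $s$ is supported at $x$ if and only if $s_Y$ is supported at a point above $x$.
\end{definition}

We use the local section conjectures in the following form. Let $C$ be a projective curve over a local field $k$. If $k=\R$ and $C$ has positive genus, the conjugacy classes of sections correspond bijectively to the connected components of $C(\R)$ (\cite{Mo}, \cite[Theorem 1.3]{Pa}). If $k$ is a finite extension of $\Q_p$ and $C$ has genus at least two, every section comes from $C(k)$ (\cite[Theorem 1.1]{OA}).

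\begin{lemma}
Let $s$ be a section of a hyperbolic curve $X$ over $k$.
\begin{enumerate}
\item[$(i)$] If $k$ is finite over $\Q$ or $\Q_p$, then $s$ is supported at no more than one point.
\item[$(ii)$] If $k$ is finite over $\Q_p$, then $s$ is supported at exactly one point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a neighbourhood with $Y^c$ of genus at least two, and let $J$ be the Jacobian of $Y^c$. Since $\bigcap_n nJ(k)=0$, Kummer theory shows that at most one point of $Y^c(k)$ induces $s_Y^c$. The image of any fixed point of $s(G_k)$ does so, which proves $(i)$. In case $(ii)$ such a point exists for each $Y$. By uniqueness these points form an element of $\varprojlim Y^c(k)$.
\end{proof}

\begin{definition}
Let $s$ be a section of a hyperbolic curve $X$ over a number field $F$. For a finite place $v$, the \emph{local point} $x_v\in X^c(F_v)$ is the support of the restriction of $s$ to $G_{F_v}$. For a field $M$ and a prime $p$ we write $M^*_{(p)}=\varprojlim_k M^*/M^{*p^k}$. Let $u$ be a unit on $X$. Pulling back its Kummer classes along $s$ gives compatible elements of the groups $F^*/F^{*N}$, and so an element of each $F^*_{(p)}$. We denote all of them by $u(s)$. If $x_v\in X(F_v)$, the localisation of $u(s)$ at $v$ is the class of $u(x_v)$.
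\end{definition}

The next criterion is known; see \cite[\S3]{Sti} and \cite[Proposition 2.4]{Zh}.

\begin{proposition}
If there is a finite subscheme $Z\subset X^c$ such that $x_v\in Z(F_v)$ for a set of places $v$ of density one, then $s$ is geometric.
\end{proposition}

\begin{proof}
Let $Y$ be a neighbourhood with $Y^c$ of genus at least two, and let $Z_Y\subset Y^c$ be the preimage of $Z$. At every place $v$ the section $s^c_Y$ comes from a point $y_v\in Y^c(F_v)$, and $y_v$ lies above $x_v$ when $v$ is finite. Given a torsor over $Y^c$ under a finite commutative group scheme, its pull-back along $s^c_Y$ is a global class whose localisations are the fibres at the $y_v$. So $(y_v)$ survives finite abelian descent. By \cite[Theorem 8.2]{Sto}, if such an adelic point on a projective curve of positive genus lies in a finite subscheme at a set of places of density one, then that subscheme has a rational point. Hence the finite sets $Z_Y(F)$ are non-empty, and so is their inverse limit.
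\end{proof}

\begin{corollary}
The section $s$ is geometric if its restriction to a finite extension of $F$ is geometric. It is also geometric if its image under a non-constant morphism to a hyperbolic curve is geometric.
\end{corollary}

\begin{proof}
By Lemma 2.2$(i)$, in both cases all the $x_v$ lie in one finite subscheme.
\end{proof}

A curve with a non-constant morphism to $U$ is hyperbolic. So Corollary 2.5 reduces Theorem 1.3 to the following statement, which occupies Sections 3 and 4.

\begin{theorem}
Every section of $U$ over a totally real number field is geometric.
\end{theorem}

\section{The hypergeometric tower}

\begin{definition}
We regard $\Qb$ as a subfield of $\C$. An action of a number field $H$ on an abelian variety or scheme $B$ is a homomorphism $H\to\End(B)\otimes\Q$. We write $V_\ell(B)$ for the first $\ell$-adic cohomology of the geometric fibre. For an embedding $\lambda:H\to\Qb_\ell$ we let $V_\lambda(B)$ be the $\lambda$-eigenspace of $V_\ell(B)\otimes\Qb_\ell$.

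Let $N>1$ be a power of an odd prime $p$. Put $E=\Q(\mu_N)$, and let $E^+$ be its maximal real subfield. The equations
\[
y_1^N=z(1-z),\qquad y_2^2=z(z-t)
\]
define a $\mu_N\times\mu_2$-cover of the projective $z$-line over $U$, branched along the disjoint sections $0,1,t,\infty$. Its normalisation is a family of projective curves over $U$. Let $\iota$ be the involution $y_2\mapsto-y_2$, and let $A\to U$ be the image of the endomorphism
\[
(1-\iota)\Big(p-\sum_{\zeta\in\mu_p}[\zeta]\Big)
\]
of the relative Jacobian. This abelian scheme is defined over $\Q$. The field $E$ acts on it over $U_E$, and the action of $E^+$ is defined over $U_{E^+}$. For $\lambda:E\to\Qb_\ell$ let $\rho_\lambda$ denote the representation of $\pi_1(U_E)$ on $V_\lambda(A)$.
\end{definition}

\begin{lemma}
For $\tau:E\to\C$ let $\mathbb V_\tau$ be the local system on $U(\C)$ formed by the $\tau$-eigenspaces of $H^1(A_t,\C)$.
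\begin{enumerate}
\item[$(i)$] $\mathbb V_\tau$ has rank two, and its Hodge numbers are $h^{1,0}=h^{0,1}=1$.
\item[$(ii)$] The local monodromy at each cusp is non-scalar, of order dividing $2N$.
\item[$(iii)$] $\mathbb V_\tau$ is irreducible. In particular its Hodge line is not flat on any open set.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre of $\mathbb V_\tau$ is the cohomology of a rank one local system on the $z$-line. Its exponents modulo $\Z$ at $0,1,t,\infty$ are
\[
a+\tfrac12,\qquad a,\qquad\tfrac12,\qquad-2a,
\]
where $a\in(0,1)$ has exact denominator $N$. None of these is an integer. Their fractional parts add up to $2$, both for $a<1/2$ and for $a>1/2$. So $(i)$ follows from the Chevalley--Weil formula (see \cite[\S2]{DM}).

By Euler's integral representation, $\mathbb V_\tau$ is the local system of a Gauss hypergeometric equation. Up to a common sign its exponents modulo $\Z$ are $\{0,a\}$ at $0$, $\{0,a+\frac12\}$ at $1$, and $\{\frac12,-2a\}$ at $\infty$. The two exponents at each cusp are distinct modulo $\Z$, which gives $(ii)$. No sum of three exponents, one from each cusp, is an integer, which gives $(iii)$.
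\end{proof}

Suppose that the semisimplified reduction of a two-dimensional representation over $\Qb_2$ is a sum of characters $\chi\oplus\chi'$. We call $\chi/\chi'$ its \emph{residual ratio}. It is defined up to inversion and is unchanged by twisting.

\begin{lemma}
Let $\lambda:E\to\Qb_2$, and use $\lambda$ to embed $\mu_N$ into $\Fb_2^*$. Then the residual ratio of $\rho_\lambda$ is the Kummer character $\theta:\pi_1(U_E)\to\mu_N$ of the unit
\[
u=4t(1-t).
\]
\end{lemma}

\begin{proof}
Let $\pi:\PP^1_U-\{0,1,t,\infty\}\to U$ be the projection and put $q(z)=z(1-z)$. Then $\rho_\lambda$ is $R^1\pi_!(q^*\mathcal K\otimes\mathcal M)$, where $\mathcal K$ is a Kummer sheaf of order $N$ on $\mathbb G_m$ and $\mathcal M$ has rank one and order two. The other direct images vanish. Reduction modulo the maximal ideal commutes with $R\pi_!$, and it makes $\mathcal M$ trivial. Let $\overline{\mathcal K}$ be the reduction of $\mathcal K$. By excision along $z=t$ we have, in the Grothendieck group of $\Fb_2$-representations of $\pi_1(U_E)$,
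\[
[\overline\rho_\lambda]=-[R\pi_!\,q^*\overline{\mathcal K}]
=[\overline{\mathcal K}_{t(1-t)}]-[R\Gamma_c(\PP^1_{\Qb}-\{0,1,\infty\},q^*\overline{\mathcal K})].
\]
The map $q:\PP^1-\{0,1,\infty\}\to\mathbb G_m$ is a double cover branched only over $1/4$. As the coefficients have characteristic two, $[q_*\Fb_2]=2[\Fb_2]-[\delta]$, where $\delta$ is the skyscraper sheaf at $1/4$. The sheaf $\overline{\mathcal K}$ is tame and geometrically non-trivial, so its compactly supported cohomology vanishes. The projection formula now gives
\[
[\overline\rho_\lambda]=[\overline{\mathcal K}_{t(1-t)}]+[\overline{\mathcal K}_{1/4}].
\]
The ratio of these two characters is $\theta^{\pm1}$.
\end{proof}

\begin{notation}
Let $F$ be a totally real number field and let $s$ be a section of $U$ over $F$. Put $K=FE^+$ and $L=FE$. Let $Y$ be the neighbourhood of $s$ which is geometrically the maximal abelian cover of $U$ of exponent $2N$. Then $Y^c$ is a twisted Fermat curve of degree $2N$, and it has ramification index $2N$ above each cusp.
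\end{notation}

\begin{proposition}
There are a number field $H\supseteq E$ and an abelian scheme $B$ over $Y^c_K$, of relative dimension $[H:\Q]$ and with an action of $H$, with the following property. Over $Y_L$ the scheme $B$ is $H$-linearly isogenous to the twist of $A\otimes_EH$ by a character $G_L\to H^*$ of finite order.
\end{proposition}

\begin{proof}
We first produce extra endomorphisms, by an argument which goes back to Shimura \cite{Sh}. Let $\mathbb H$ be the local system $H_1(A_t,\Q)$ on $Y(\C)$. It has rank two over $E$. The polarisation inherited from the Jacobian is the trace of a flat skew-hermitian form $h$ with values in $E$. By Lemma 3.2$(ii)$ the determinant of $\mathbb H$ over $E$ is trivial on $Y(\C)$. So there is also a flat, non-degenerate, alternating $E$-bilinear form $\omega$. Define an $E$-antilinear automorphism $j$ of $\mathbb H$ by $h(x,jy)=\omega(x,y)$.

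By Lemma 3.2$(i)$ both Hodge summands are isotropic for $\omega$. Hence the traces of $h$ and $\omega$ are both perfect pairings of Hodge structures, and $j$ preserves the Hodge structure. In an $h$-orthogonal basis with $\omega(e_1,e_2)=1$ one finds $j^2=1/(h(e_1,e_1)h(e_2,e_2))\in E^+$. So $D=E\oplus Ej$ is a quaternion algebra over $E^+$.

A flat $E$-linear endomorphism which preserves the Hodge structure lies in $E$. Indeed, otherwise some Hodge line would be one of its eigenlines, and so would be flat. Thus $D$ is the whole commutant of $E^+$ among the endomorphisms of the variation $\mathbb H$. By \cite[4.4.3]{De} and the rigidity of endomorphisms, $D$ is the commutant of $E^+$ in $\End(A_{Y_{\Qb}})\otimes\Q$. In particular $G_K$ acts on the $E^+$-algebra $D$ through a finite quotient.

For $H\supseteq E$ we have $D\otimes_{E^+}H=\End_H(W)$ with $W=H^2$. So this action is a homomorphism $G_K\to\mathrm{PGL}(W)$. By Tate's theorem \cite[\S6]{Se2}, after enlarging $H$ it lifts to a linear action of $G_K$ on $W$ with finite image.

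We now work up to isogeny over the function field of $Y_K$. Put $A_H=A\otimes_{E^+}H$, which has dimension $2[H:\Q]$. Inside the twisted square $\Hom_H(W,A_H)$ let $B$ be the abelian subvariety cut out by the conditions $\phi(dw)=d\phi(w)$ for $d\in D$. These conditions are permuted by $G_K$, so $B$ and its action of $H$ are defined over this function field. Evaluation is a $D$-linear isogeny $B\otimes_HW\to A_H$, so $\dim B=[H:\Q]$. The group $G_L$ fixes $E\subset D$, and hence preserves the two eigenlines of $E$ in $W$. Under the isogeny one of these lines corresponds to the factor $A\otimes_EH$ of $A_H$. This gives the stated property.

Finally, by Lemma 3.2$(ii)$ the inertia groups at the cusps of $Y$ act trivially on $V_\ell(B)$. So $B$ extends to an abelian scheme over $Y^c_K$.
\end{proof}

Fix a polarisation of $B$. By Lemma 3.2$(iii)$ the induced morphism from $Y^c_K$ to the coarse moduli space of polarised abelian varieties is non-constant, so it has finite fibres. We call it the moduli map.

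For $\lambda:H\to\Qb_\ell$ let $r_\lambda$ be the two-dimensional representation of $G_K$ obtained by pulling back $V_\lambda(B)$ along $s^c_Y$. By Proposition 3.5,
\[
r_\lambda|_{G_L}\text{ is a twist of }\rho_\lambda\circ s|_{G_L}\text{ by a character of finite order.}\tag{3.5.1}
\]
At every place $v$ of $K$ the section $s^c_Y$ comes from a point $y_v\in Y^c(K_v)$, and
\[
r_\lambda|_{G_{K_v}}\cong V_\lambda(B_{y_v})\quad\text{for all }\lambda.\tag{3.5.2}
\]

\begin{lemma}
There is a finite set $S$ of places of $K$ such that the following holds for all $\ell$ and all $\lambda:H\to\Qb_\ell$.
\begin{enumerate}
\item[$(i)$] If $v\notin S$ and $v\nmid\ell$, then $r_\lambda$ is unramified at $v$. The characteristic polynomial of the geometric Frobenius is the image of a polynomial in $H[T]$ which is independent of $\lambda$, and whose roots are Weil numbers of weight one.
\item[$(ii)$] If $v\mid\ell$, then $r_\lambda$ is de Rham at $v$, with Hodge--Tate weights $0$ and $1$ for every embedding $K_v\to\Qb_\ell$. It is crystalline if $v\notin S$.
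\item[$(iii)$] Every complex conjugation has determinant $-1$.
\item[$(iv)$] $r_\lambda$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $S$ so that $Y_K^c$ has a smooth proper model over the $S$-integers over which $B$ extends as an abelian scheme. By properness $B_{y_v}$ has good reduction for $v\notin S$. By Lemma 3.2$(i)$ its Lie algebra is free of rank one over $H\otimes K_v$, for every $v$. So $(i)$ and $(ii)$ follow from (3.5.2). At a real place, complex conjugation acts $H$-linearly on the cohomology of $B_{y_v}$ and exchanges the Hodge summands. This gives $(iii)$. A one-dimensional subrepresentation of $r_\lambda$ would be a de Rham character of a totally real field. It would therefore be a power of the cyclotomic character times a character of finite order. Its weight would be even, contrary to $(i)$.
\end{proof}

\begin{proposition}
If some $r_\lambda$ is reducible on an open subgroup of $G_K$, then $s$ is geometric.
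\end{proposition}

\begin{proof}
Suppose that $r_\lambda$ is reducible on $G_M$, where $M|K$ is a finite Galois extension. Its two constituents are de Rham, so they come from algebraic Hecke characters $\psi_1,\psi_2$ of $M$ (see \cite[Chapter III]{Se1}). By Lemma 3.6$(iv)$ every $r_{\lambda'}|_{G_M}$ is semisimple. So by Chebotarev's theorem it is the sum of the corresponding realisations of $\psi_1$ and $\psi_2$. These have different Hodge--Tate weights, so $\psi_1/\psi_2$ has infinite order. Hence the finite places $v$ of $M$ which are not above $S$ and satisfy $\psi_1(v)\ne\psi_2(v)$ have density one. Let $v$ be one of them, of residue characteristic $q$.

The representation $V_q(B_{y_v})\otimes\Qb_q$ of $G_{M_v}$ is a sum of crystalline characters. The linearised crystalline Frobenius acts by a scalar on the filtered module of each of them, so it preserves the Hodge filtration. By \cite[Theorem 3.15]{BO} the Frobenius endomorphism of the reduction of $B_{y_v}$ therefore lifts to an element $\phi_v\in\End(B_{y_v})\otimes\Q$. The algebra $H[\phi_v]$ is \'etale of degree two over $H$, so it has degree $2\dim B_{y_v}$ over $\Q$. Let $\mathcal O_v$ be the order $H[\phi_v]\cap\End(B_{y_v})$.

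We claim that the absolute discriminant of $\mathcal O_v$ is independent of $v$. Let $\ell$ be any prime, and let $V$ be the $H\otimes\Q_\ell[G_M]$-module obtained by pulling back $V_\ell(B)$. It contains the lattice given by integral cohomology, and the isomorphism $V\cong V_\ell(B_{y_v})$ behind (3.5.2) respects this lattice. The two characters remain distinct on $G_{M_v}$: by the choice of $v$ if $\ell\neq q$, and by their weights if $\ell=q$. So the $H$-linear commutant of $G_{M_v}$ in $\End(V)$ has rank two over $H\otimes\Q_\ell$. It contains both $H[\phi_v]\otimes\Q_\ell$ and the $H$-linear commutant of $G_M$, and these also have rank two. Hence the three algebras coincide. Thus $\mathcal O_v\otimes\Z_\ell$ is the stabiliser of the lattice in an algebra which does not depend on $v$. This proves the claim.

There are only finitely many orders of given degree and discriminant. For each of them there are only finitely many abelian varieties in characteristic zero with complex multiplication by it, up to geometric isomorphism, and all are defined over $\Qb$. Each of these has finitely many polarisations of given degree up to isomorphism \cite{NN}. As the moduli map has finite fibres, our points $y_v$ lie in one finite subscheme of $Y^c_M$. By Proposition 2.4 the section $s$ is geometric over $M$, and by Corollary 2.5 it is geometric.
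\end{proof}

\section{The algebraicity of the local points}

Over a $p$-adic field the Tate modules of an abelian variety do not in general determine its isogeny class. In the supercuspidal case they do. Arguments of this kind were used by Volkov \cite{Vo} for elliptic curves.

\begin{lemma}
Let $k$ be a finite extension of $\Q_p$ with $p$ odd. Let $B_1,B_2$ be abelian varieties over $k$ with an action of a number field $H$. Assume that $V_\lambda(B_1)\cong V_\lambda(B_2)$ as $G_k$-modules for all embeddings $\lambda$ of $H$ into $\Qb_2$ and into $\Qb_p$. Assume also that this module is irreducible for some $\lambda_0:H\to\Qb_2$. Then $B_1$ and $B_2$ are $H$-linearly isogenous over $\overline k$.
\end{lemma}

\begin{proof}
By irreducibility the monodromy operator vanishes on $V_{\lambda_0}(B_i)$. The rational character group of the toric part of the semistable reduction of $B_i$ is a vector space over $H$, so it must be zero. Hence $B_1$ and $B_2$ have good reduction over a finite Galois extension $k'|k$. Let $\mathcal B_i$ be their models over the integers of $k'$, and let $\overline B_i$ be the special fibres. The group $\Gamma=\Gal(k'|k)$ acts semilinearly on these schemes. Put
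\[
P=\big(\Hom_H(\overline B_1,\overline B_2)\otimes\Q\big)^\Gamma .
\]
By Tate's theorem \cite{Ta1},
\[
P\otimes_{H,\lambda_0}\Qb_2=\Hom_{G_k}(V_{\lambda_0}(B_2),V_{\lambda_0}(B_1)).
\]
The right hand side has dimension one by Schur's lemma, so $P=Hm$ for some $m\neq0$. By the $p$-adic form of the same theorem \cite{WM}, $P\otimes\Q_p$ is the space of $\Gamma$-invariant $H$-linear maps $\overline B_1[p^\infty]\to\overline B_2[p^\infty]$ up to isogeny.

The hypothesis implies that the rational $p$-adic Tate modules of $B_1$ and $B_2$ are isomorphic as $H\otimes\Q_p[G_k]$-modules. By Tate's full faithfulness theorem \cite{Ta2} we get a $\Gamma$-invariant $H$-linear quasi-isogeny $f:\mathcal B_1[p^\infty]\to\mathcal B_2[p^\infty]$. Its reduction equals $am$ for some $a\in H\otimes\Q_p$. The element $a$ is invertible, because $f$ is a quasi-isogeny. So $m$ lifts to the quasi-isogeny $a^{-1}f$ of $p$-divisible groups. By the Serre--Tate theorem and formal GAGA a non-zero multiple of $m$ lifts to an $H$-linear isogeny $\mathcal B_1\to\mathcal B_2$.
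\end{proof}

In the rest of this section $F$ is totally real, and $s$ is a section of $U$ over $F$ which is \emph{not} geometric. We will reach a contradiction. By Proposition 3.7, for every $N$ the representations $r_\lambda$ are irreducible on all open subgroups.

\begin{notation}
Let $S_0$ be the finite set of places of $F$ which lie above $2$ or are ramified over $\Q$. Let $w\notin S_0$ be a finite place of residue characteristic $p$. Fix an embedding $\Qb\to\overline F_w$ over $F$, and write $w$ also for the place which it induces on any finite extension of $F$. We say that a power $N$ of $p$ is \emph{critical} for $(s,w)$ if $u(s)$ is non-trivial in $F_w^*/F_w^{*N}$, where $u=4t(1-t)$.
\end{notation}

\begin{lemma}
Let $N$ be critical for $(s,w)$. Then $\theta\circ s$ is non-trivial on $G_{L_w}$, and $r_\lambda|_{G_{K_w}}$ is irreducible for every $\lambda:H\to\Qb_2$.
\end{lemma}

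\begin{proof}
As $F_w$ is unramified over $\Q_p$, we have $\Gal(L_w|F_w)=(\Z/N)^*$, and $K_w$ is the fixed field of $-1$. This central element acts by inversion on $\mu_N$, which has odd order. So $H^1(\Gal(L_w|F_w),\mu_N)=0$, and $F_w^*/F_w^{*N}$ injects into $L_w^*/L_w^{*N}$. The first claim follows.

Suppose that $r_\lambda|_{G_{K_w}}$ is reducible. By Lemma 3.3 and (3.5.1), the character $\theta\circ s$ of $G_{L_w}$ then extends to $G_{K_w}$. So it is invariant under conjugation by an element $\sigma\in G_{K_w}-G_{L_w}$. But it is the Kummer character of an element of $F_w$, and $\sigma$ inverts $\mu_N$, so conjugation by $\sigma$ inverts it. This is impossible for a non-trivial character of odd order.
\end{proof}

\begin{lemma}
Let $N$ be critical for $(s,w)$. Then there are a totally real finite extension $K_1|K$ with $K_{1,w}=K_w$, and an abelian variety $B_0$ over $K_1$ with an action of $H$, such that $V_\lambda(B_0)\cong r_\lambda|_{G_{K_1}}$ for all $\lambda$.
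\end{lemma}

\begin{proof}
We use the following known results.
\begin{enumerate}
\item[(a)] A weakly compatible system over a totally real field which is polarised, totally odd, regular and irreducible becomes cuspidal automorphic over a totally real finite Galois extension \cite[Theorem 5.4.1]{BLGGT}.
\item[(b)] Automorphy descends along a solvable Galois extension of totally real fields if the representation is irreducible over the larger field \cite[Lemma 2.2.2]{BLGGT}.
\item[(c)] The $\ell$-adic representations of a Hilbert cusp form $\Pi$ of parallel weight two are compatible with the local Langlands correspondence at all places prime to $\ell$ (\cite{Ca}, \cite{Tay}).
\item[(d)] If such a $\Pi$ is essentially square integrable at some finite place, then its compatible system is the first cohomology of an abelian variety with an action of the Hecke field of $\Pi$. This variety is a factor of the Jacobian of a Shimura curve (\cite{Ca}, \cite[\S3.2]{YZZ}).
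\end{enumerate}
A system of rank two is polarised by its determinant, so Lemma 3.6 verifies the hypotheses of (a). Let $K_2|K$ be the extension which (a) provides, and let $K_1$ be the fixed field of the decomposition group at $w$. Then $K_{1,w}=K_w$, and $K_2|K_1$ is solvable. By (b) the system comes from a Hilbert cusp form $\Pi$ over $K_1$, which has parallel weight two by Lemma 3.6$(ii)$. By (c) and Lemma 4.3 the component $\Pi_w$ is supercuspidal. So (d) applies, whatever the parity of $[K_1:\Q]$. The Hecke field embeds in $H$ by Lemma 3.6$(i)$, and extending the coefficients to $H$ gives $B_0$.
\end{proof}

\begin{proposition}
Let $N$ be critical for $(s,w)$. Then $x_w$ is a point $b\in U(\Qb)$, and $u(s)=u(b)$ modulo $N$-th powers in $F(b,\mu_N)$.
\end{proposition}

\begin{proof}
By (3.5.2) and Lemmas 4.3 and 4.4, we may apply Lemma 4.1 to $B_{y_w}$ and $B_0$ over $K_w$. So over $\overline F_w$ the variety $B_{y_w}$ is a quotient of $B_0$ by a finite subgroup. It is therefore defined over $\Qb$, and so are all its polarisations. As the moduli map has finite fibres, $y_w$ is a point $y\in Y^c(\Qb)$. Its image $b\in\PP^1(\Qb)$ is $x_w$. The isogeny between $B_y$ and $B_0$ is defined over a number field. Fix $\lambda:H\to\Qb_2$. Then $V_\lambda(B_y)$ and $r_\lambda$ are isomorphic on an open subgroup of $G_K$.

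Suppose that $b$ is a cusp. Let $\Delta\subset\pi_1(U_L)$ be the stabiliser of a point of $\widetilde U$ above $y$. It normalises its inertia subgroup, whose image under $\rho_\lambda$ is finite and non-scalar by Lemma 3.2$(ii)$. So an open subgroup of $\Delta$ centralises this image, and hence acts reducibly. By Proposition 3.5, $V_\lambda(B_y)$ is then reducible on an open subgroup of $G_K$, and so is $r_\lambda$. This is excluded, so $b\in U(\Qb)$.

Now $\rho_\lambda\circ s$ and $V_\lambda(A_b)$ are both representations of $G_{L(b)}$. They are isomorphic and irreducible on some open normal subgroup. The space of intertwiners for this subgroup is a line on which $G_{L(b)}$ acts. So the two representations are twists of each other on all of $G_{L(b)}$. By Lemma 3.3 we get $\theta\circ s=\theta_b^{\pm1}$ on $G_{L(b)}$, where $\theta_b$ is the Kummer character of $u(b)$. Over $F_w$ the section $s$ comes from $b$, so $\theta\circ s=\theta_b$ on the subgroup $G_{L_w}$. There this character is non-trivial of odd order. Hence the sign is $+$, which is the second claim.
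\end{proof}

\begin{proposition}
Let $w\notin S_0$ be any finite place, of residue characteristic $p$. Then $x_w$ is a point $b\in U(\Qb)$, and there is an integer $n\geq1$ such that
\[
t(s)^n=b^n\quad\text{and}\quad(1-t)(s)^n=(1-b)^n\quad\text{in }F(b)^*_{(p)}.\tag{4.6.1}
\]
\end{proposition}

\begin{proof}
Let $\gamma$ be the automorphism $t\mapsto1/(1-t)$ of $U$, which has order three. The units $u_i=u\circ\gamma^i$ are
\[
u_0=4t(1-t),\qquad u_1=-\frac{4t}{(1-t)^2},\qquad u_2=-\frac{4(1-t)}{t^2}.
\]
They satisfy
\[
u_0u_1u_2=64,\qquad u_0/u_1=-(1-t)^3,\qquad u_0/u_2=-t^3.\tag{4.6.2}
\]
Call an index $i$ good if $u_i(s)$ is non-trivial in $(F_w)^*_{(p)}$. In that case all large powers of $p$ are critical for $(\gamma^i_*s,w)$, and $\gamma^i_*s$ is not geometric. The kernel of $F_w^*\to(F_w)^*_{(p)}$ consists of roots of unity, so it does not contain $64$. Hence some index is good. By Proposition 4.5, $x_w$ is a point $b\in U(\Qb)$.

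We claim that at least two indices are good. If $i$ is not good, then $u_i(b)$ is a root of unity. Suppose that two indices are not good. Then $u_0(b')$ and $u_1(b')$ are roots of unity for some $b'$ in the $\gamma$-orbit of $b$. By (4.6.2), $1-b'$ is a root of unity. So $b'$ is an algebraic integer. But $4b'=u_0(b')/(1-b')$ is a root of unity too, which is absurd.

Put $M=F(b)$. Choose an integer $m\geq1$ such that $1+m$ is a value of the $p$-adic cyclotomic character on $G_M$. For every power $N$ of $p$, the kernel of
\[
M^*/M^{*N}\longrightarrow M(\mu_N)^*/M(\mu_N)^{*N}
\]
is $H^1(\Gal(M(\mu_N)|M),\mu_N)$. This group is killed by $m$, because a central element acts on $\mu_N$ as $1+m$. Proposition 4.5, applied to all large $N$, therefore gives $u_i(s)^m=u_i(b)^m$ in $M^*_{(p)}$ for each good $i$. By the first relation in (4.6.2) this holds for all three indices. The other two relations give (4.6.1) with $n=3m$.
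\end{proof}

\begin{proof}[Proof of Theorem 2.6]
Suppose that $s$ is not geometric. For each finite place $w\notin S_0$ let $b_w$ be the algebraic number given by Proposition 4.6.

Let $v\notin S_0$ be another finite place. We now know that $x_v\in U(F_v)$. So for every prime $p$ the valuation of $t(s)\in F^*_{(p)}$ at $v$ is the integer $\ord_v(x_v)$. Taking valuations in (4.6.1) we get, for every place $v'$ of $F(b_w)$ above $v$,
\[
\ord_{v'}(b_w)=e(v'|v)\ord_v(x_v),\qquad\ord_{v'}(1-b_w)=e(v'|v)\ord_v(1-x_v).
\]
Applied to a single $w$, this shows that $x_v$ and $1-x_v$ are units for all $v$ outside a finite set $S\supseteq S_0$. Applied to an arbitrary $w$, it then shows that $b_w$ and $1-b_w$ are units away from this same set $S$.

Let $M$ be the Galois closure of $F(b_w)$ over $F$, and let $p$ be the residue characteristic of $w$. Every $\sigma\in\Gal(M|F)$ fixes the image of $t(s)$ in $M^*_{(p)}$. So by (4.6.1) the element $\sigma(b_w)/b_w$ has finite order in $M^*_{(p)}$. Since $M^*$ modulo torsion is a free abelian group, $\sigma(b_w)/b_w$ is a root of unity. Hence some power of $b_w$ lies in $F$. The same argument applies to $1-b_w$. Thus both numbers lie in the group
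\[
\Lambda=\{a\in\Qb^*\mid a^n\in\mathcal O_{F,S}^*\text{ for some }n\geq1\},
\]
which has finite rank and does not depend on $w$. The equation $a+a'=1$ has only finitely many solutions in a subgroup of $\C^*$ of finite rank (see \cite{BeS}). So the points $x_w$ with $w\notin S_0$ lie in one finite subscheme of $U$. By Proposition 2.4 the section $s$ is geometric, contrary to our assumption.
\end{proof}

\section{Applications to hyperelliptic curves}

\begin{notation}
Let $F$ be a totally real number field and let $f\in F[x]$ be separable of degree at least three. Let $X$ be the affine curve $y^2=f(x)$, which is hyperbolic, and let $s$ be a section of $X$. If $e\in F$ is a root of $f$, the divisor of $x-e$ on $X$ is divisible by two. So $\sqrt{x-e}$ defines a class $\xi_e\in H^1(X,\mu_2)$. We put $c_e=s^*\xi_e\in F^*/F^{*2}$.
\end{notation}

The cover in the next proof is the one which Siegel used for integral points on hyperelliptic curves. The sign condition allows us to construct it without leaving totally real fields.

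\begin{proposition}
Assume that $f$ has three roots $e_1,e_2,e_3\in F$ such that $c_{e_1},c_{e_2},c_{e_3}$ have the same sign at each real place. Then $s$ is geometric.
\end{proposition}

\begin{proof}
The field $F(\sqrt{c_{e_1}c_{e_2}},\sqrt{c_{e_1}c_{e_3}})$ is totally real. By Corollary 2.5 we may replace $F$ by it, and so assume that the three classes are represented by one element $c\in F^*$. The quadratic characters of $\pi_1(X)$ attached to the functions $(x-e_i)/c$ are then trivial on $s(G_F)$. The intersection of their kernels defines a neighbourhood $Y$ of $s$. It carries regular functions $z_i$ with $z_i^2=(x-e_i)/c$. For $i\neq j$ we have
\[
(z_i-z_j)(z_i+z_j)=(e_j-e_i)/c,
\]
so $z_i-z_j$ is a unit on $Y$. Hence
\[
t=\frac{z_1-z_2}{z_1-z_3},\qquad1-t=\frac{z_2-z_3}{z_1-z_3}
\]
define a morphism $Y\to U$. It is non-constant, because the functions $\sqrt{x-e_i}$ are linearly independent. By Theorem 1.3 the section $s_Y$ is geometric, and so is $s$.
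\end{proof}

Theorem 1.4 is the case $F=\Q$ of the following result.

\begin{theorem}
If $F$ has degree $d$ and $f$ has more than $2^{d+1}$ roots in $F$, then the section conjecture holds for $X$.
\end{theorem}

\begin{proof}
An element of $F^*/F^{*2}$ has one of $2^d$ systems of signs. So for every section three of the classes $c_e$ have the same signs, and Proposition 5.2 applies.
\end{proof}

\begin{corollary}
Let $C$ be a projective hyperelliptic curve over $\Q$ with at least six rational Weierstrass points, and let $P$ be one of them. A section of $C$ comes from a rational point if and only if it lifts to a section of $C-\{P\}$.
\end{corollary}

\begin{proof}
Theorem 1.4 applies to $C-\{P\}$, which gives one implication. Conversely, the sections of rational points other than $P$ lift. So does that of $P$, because the decomposition group at a rational cusp splits over $G_\Q$.
\end{proof}

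Now let $F=\Q$, and let $f$ be monic of degree $2g+1\geq3$ with only real roots. Then $X^c(\R)$ consists of the component containing the cusp $\infty$ and of $g$ ovals. By the real section conjecture every section of $X$ singles out one of these components. Let $J$ be the Jacobian of $X^c$. For an oval $O$ let $\delta(O)\in J(\R)/2J(\R)$ be the class of $P-\infty$ for any $P\in O$. It is non-zero, since $x(P)-e<0$ for the largest root $e$.

\begin{theorem}
Every section of $X$ whose real component contains $\infty$ is geometric. In particular, the section conjecture holds for $X$ if none of the $g$ classes $\delta(O)$ is in the image of the $2$-Selmer group of $J$.
\end{theorem}

\begin{proof}
Let $F'$ be the splitting field of $f$, which is totally real. As $f$ has odd degree, the classes $\xi_e$ extend to $X^c_{F'}$. Let $s$ be as in the first claim. Over $\R$ the induced section of $X^c$ comes from a point $P$ such that $x(P)$ exceeds all roots of $f$. For every embedding $\sigma:F'\to\R$ the sign of $\sigma(c_e)$ is that of $x(P)-\sigma(e)$. So all the $c_e$ are totally positive, and $s$ is geometric by Proposition 5.2 and Corollary 2.5.

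For the second claim, embed $X^c$ in $J$ using $\infty$, and pull back the torsor $2:J\to J$ along a section $s$. As $s$ is geometric at all places, we obtain an element of the $2$-Selmer group. Its real image is $\delta(O)$ if the component of $s$ is the oval $O$.
\end{proof}

We count the curves as in \cite{BG}. Thus we take $f=x^{2g+1}+\sum_{i\geq2}a_ix^{2g+1-i}$ with $a_i\in\Z$, such that no prime $q$ satisfies $q^{2i}\mid a_i$ for all $i$. We order these polynomials by $\max_i|a_i|^{1/i}$.

\begin{corollary}
Among the polynomials $f$ with $2g+1$ distinct real roots, those for which the section conjecture holds for $X$ have lower density at least $1-g2^{1-g}$.
\end{corollary}

\begin{proof}
In this family the groups $J(\R)/2J(\R)$ have order $2^g$, and the ordering of the roots identifies them with each other. Bhargava and Gross proved that the $2$-Selmer group has on average two non-zero elements, and that the images of these elements in $J(\R)/2J(\R)$ are equidistributed \cite[Theorems 11.1 and 12.4]{BG}. So the average number of Selmer elements whose image is one of the $\delta(O)$ is at most $2g/2^g$. Now apply Theorem 5.5.
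\end{proof}

\begin{example}
Let $a\geq4$ be an integer congruent to $0$ or $1$ modulo $4$. Then the section conjecture holds for the once punctured elliptic curve
\[
X:\quad y^2=x(x^2+ax+1).
\]
Indeed, the roots are real and $0$ is the largest. Suppose that the real component of a section $s$ is the oval, so that $c_0<0$. The fibre of $\xi_0$ is locally constant on $X^c(\Q_q)$. So at each prime $q$ the class $c_0$ is represented by $x(P)$ for some $P\in X(\Q_q)$ with $y(P)\neq0$. The equation shows that $x(P)$ has even valuation. Hence $c_0=-1$. Taking $q=2$ and $x(P)=-z^2$, we find that $-z^4+az^2-1$ is a square in $\Q_2$. Replacing $z$ by $1/z$ if necessary, we may assume that $z\in\Z_2$. Modulo $4$ this number is $-1$ if $z$ is even and $a-2$ if $z$ is odd, so it is not a square. Thus no such $s$ exists, and Theorem 5.5 applies.

Now let $n\geq7$ be congruent to $\pm1$ modulo $8$, and put $a=(n^2-17)/4$. Then $a$ is divisible by $4$, and $P=(4,2n)$ is a rational point of $X$. It has infinite order by the Nagell--Lutz theorem, since $x(2P)=225/(16n^2)$ is not an integer. So infinitely many of these elliptic curves have positive rank.
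\end{example}

\end{document}
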